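\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Int}{\operatorname{Int}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{qu}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Positive curvature over surfaces and the existence of Liouville fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed almost contact manifold of dimension $2n-1\geq5$ carries a Liouville fillable contact structure whenever its first Chern class is non-zero on some sphere. Hence every almost contact manifold carries one after a single connected sum with $S^2\times S^{2n-3}$. We also prove an existence $h$-principle for Liouville domains with handles of index at most $2n-3$. The starting point is that orderability obstructs positively curved connections over the two-sphere, but never over surfaces of high genus. As applications we obtain orderable and non-orderable fillable structures on manifolds that admit no Weinstein filling.
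\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed cooriented contact manifold is \textbf{orderable} if it has no contractible positive loop of contactomorphisms \cite{EP}. Much of what is known about this property comes from fillings. A Liouville filling with non-zero symplectic homology forces orderability \cite{CCD}. In the opposite direction, the ideal boundary of $W\times\C^2$ is non-orderable for every Liouville manifold $W$ \cite{EKP}. Hedicke and Shelukhin \cite{HS} reproved this through the contact Hofer norm, and extended it to $W\times\C$ for Weinstein $W$ of dimension at least four and to $S^1\times S^2$. See \cite{He} for an overtwisted example.

The reach of these results depends on a more basic question: which manifolds are Liouville domains, and which manifolds bound them? In the Weinstein category the answer is known. For $n\geq3$, an almost complex $2n$-manifold with boundary is Weinstein exactly when it is built from handles of index at most $n$ \cite{El,CE}. Bowden, Crowley and Stipsicz \cite{BCS1,BCS2} deduced a bordism criterion for Weinstein fillability, which many almost contact manifolds fail. Liouville domains violating the index bound were found in \cite{Mc,Ge,Mit,MNW,Hu}, and have been used to build contact manifolds with Liouville but no Weinstein fillings, see \cite{BGMZ}. These constructions begin with special geometric or dynamical models. To our knowledge there has been no general existence theorem.

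Our main result is the following.

\begin{theorem}\label{thm:fill}
Let $M$ be a closed connected manifold of dimension $2n-1\geq5$ with an almost contact structure $\zeta$. Suppose that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The class $c_1(\zeta)$ does not vanish on $\pi_2(M)$.
\item $M$ is simply connected and $2n-1\not\equiv1\pmod 8$.
\end{enumerate}
Then $\zeta$ is homotopic to a Liouville fillable contact structure, which can be chosen to be orderable.
\end{theorem}

Case (i) places no restriction on the fundamental group or on any bordism class of $M$. In particular it yields:

\begin{cor}\label{cor:stable}
For every closed connected almost contact manifold $M$ of dimension $2n-1\geq5$, the manifold $M\#(S^2\times S^{2n-3})$ carries a Liouville fillable contact structure.
\end{cor}

Two constructions enter the proof. The first extends Eliashberg's existence theorem from index $n$ to index $2n-3$, at the price of giving up the Weinstein condition.

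\begin{theorem}\label{thm:hp}
Let $(W,J)$ be a compact almost complex cobordism of dimension $2n\geq6$, built on $\partial_-W$ from handles of index at most $2n-3$. Suppose that $\partial_-W$ is empty, or that $J$ is induced along it by a contact structure $\xi_-$. Then $W$ has a Liouville cobordism structure with negative end $\xi_-$ which is homotopic to $J$ relative to $\partial_-W$.
\end{theorem}

No overtwistedness is assumed here, in contrast to \cite{EM}. By \cite{Wa}, the hypothesis on the handles holds whenever $(W,\partial_+W)$ is $2$-connected. For example, $V\times D^2$ is a Liouville domain for every compact connected almost complex manifold $V$ with non-empty boundary.

The second construction is the one related to orderability.

\begin{theorem}\label{thm:surf}
Let $(F,\lambda)$ be a Liouville manifold of positive dimension. For every closed oriented surface $\Sigma$ of sufficiently large genus, $F\times\Sigma$ has a Liouville structure which restricts to $\lambda$ on each fibre and whose Liouville field is that of $F$ outside a compact set.
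\end{theorem}

\begin{remark}
A form as in Theorem \ref{thm:surf} defines a connection over $\Sigma$ whose curvature is a positive Hamiltonian. For $\Sigma=S^2$, its holonomies around the circles of latitude would give a contractible positive loop on the ideal boundary of $F$. So genus zero is impossible when this boundary is orderable. In higher genus, a positive Hamiltonian can be produced from commutators. The relation between curvature, genus and commutators is classical; see \cite{Gi} for contact structures on circle bundles, \cite{En} for Hofer geometry and \cite{Le} for contact fibrations.
\end{remark}

Combining Theorem \ref{thm:hp} with \cite{EKP,HS} gives new tight examples on the non-orderable side.

\begin{cor}\label{cor:nonord}
For every closed connected almost complex manifold $X$, the manifold $X\times S^7$ carries a non-orderable contact structure with a Liouville filling diffeomorphic to $X\times D^8$.
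\end{cor}

\subsection{Outline of the proofs}

First, we thicken a handle of index at most $2n-3$ to a product $C\times D^2$, where $C$ is a cobordism of dimension $2n-2$. Its negative end can be realized as an overtwisted contact submanifold by the $h$-principle of Casals, Pancholi and Presas \cite{CPP}. Then $C$ is a Liouville cobordism by the theorem of Eliashberg and Murphy \cite{EM}. Since a tight manifold may contain an overtwisted submanifold with a thin neighbourhood, $C\times D^2$ can be attached once the disc is small. This proves Theorem \ref{thm:hp}.

Second, we write a positive function on $F$ as a sum of Poisson brackets and spend one handle of $\Sigma$ on each bracket. This proves Theorem \ref{thm:surf}. Passing to branched covers and iterating, we obtain Liouville structures on $\C\times\Sigma_1\times\dots\times\Sigma_{n-1}$. They serve as substitutes for handles of index $2n-2$, and can be attached along arbitrarily thin neighbourhoods of a standard contact sphere of codimension two.

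Finally, we use the substitutes to find a Liouville fillable manifold bordant to $M$ over its fundamental group. Surgery as in \cite{Kr,BCS1} turns the bordism into one to which Theorem \ref{thm:hp} applies.

\subsection{Future directions}

Our method does not prove Theorem \ref{thm:fill} for all almost contact manifolds. For instance, it says nothing about aspherical ones. The reason is that the surfaces $\Sigma_j$ carry a non-zero first Chern class. We can make it divisible by any given integer, but we cannot make it vanish.

\begin{qu}
Is every almost contact structure on a closed manifold of dimension at least five homotopic to a Liouville fillable one? Does Theorem \ref{thm:hp} extend to handles of index $2n-2$?
\end{qu}

\begin{qu}
Can the contact structures in Theorem \ref{thm:fill} be chosen non-orderable?
\end{qu}

\section{Background}

\subsection{Liouville cobordisms}

A \textbf{Liouville cobordism} is a compact manifold $W$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the Liouville field $Z$, defined by $\iota_Zd\lambda=\lambda$, points inwards along $\partial_-W$ and outwards along $\partial_+W$. It is a \textbf{Liouville domain} if $\partial_-W=\emptyset$. A \textbf{Liouville manifold} is the completion of a Liouville domain. Its \textbf{skeleton} is the set of points whose forward orbit under $Z$ is bounded. We write $\lambda_{\st}$ for the radial Liouville form on $\C^k$ and $\xi_{\st}$ for the contact structure it induces on the unit sphere.

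After multiplying $\lambda$ by a small constant and moving $\partial_+W$ along $Z$, we can arrange that $\lambda$ restricts to any given contact form on $\partial_+W$. We do this without comment. We will need two ways of gluing; compare \cite{Av} for related handle attachments.

\begin{lemma}\label{lem:thin}
Let $W$ and $C$ be Liouville cobordisms of dimensions $2n$ and $2n-2$, and put $\alpha=\lambda_C|_{\partial_-C}$. Suppose that a neighbourhood of $\partial_-C\times D^2_\epsilon$, with the contact form $\alpha+\lambda_{\st}$, is contact embedded in $\partial_+W$. Then $W\cup(C\times D^2_\epsilon)$ is a Liouville cobordism after rounding corners.
\end{lemma}

\begin{proof}
We may assume that the embedding preserves contact forms. The Liouville field of $\lambda_C+\lambda_{\st}$ enters $C\times D^2_\epsilon$ through $\partial_-C\times D^2_\epsilon$ and exits through the other faces. Near $\partial_-C$ we have $\lambda_C=e^s\alpha$, and the substitution $z=e^{s/2}z'$ turns the form into $e^s(\alpha+\lambda_{\st}(z'))$. So it glues to the form on $W$. Near the concave corner the union is
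\[
\{s\leq\max(0,\,2\log(\epsilon/|z'|))\},
\]
and we smooth the maximum. The convex corner is rounded as usual.
\end{proof}

\begin{lemma}\label{lem:transplant}
Let $E$ be a Liouville cobordism with $\partial_-E=U\cup T$, where $U$ and $T$ are compact domains meeting along their common boundary. Suppose that every flow line starting in $T$ reaches $\partial_+E$. Identify $T$ with its image in $\partial_+E$, and put $R=\partial_+E\setminus\Int T$. If a neighbourhood of $U$ is contact embedded in a Liouville fillable manifold $N$, then the contact manifold $(N\setminus\Int U)\cup R$ is Liouville fillable.
\end{lemma}

\begin{proof}
Choose a contact form on $N$ that agrees with $\lambda_E$ near $U$. The flow lines starting in a neighbourhood of $T$ fill a region $\{0\leq s\leq\tau\}$ in its symplectization, where $\tau>0$ is the exit time. Extend $\tau$ from a neighbourhood of $\partial U$ to a positive function on $N\setminus\Int U$. Replace the region over $T$ by the region $\{0\leq s\leq\tau\}$ over $N\setminus\Int U$. This gives a Liouville cobordism from $N$ to $(N\setminus\Int U)\cup R$.
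\end{proof}

\subsection{Almost contact structures}

An \textbf{almost contact structure} on an oriented manifold $M^{2n-1}$ is a cooriented hyperplane field with a conformal symplectic structure inducing the orientation. Up to homotopy this is the same as a complex structure on $TM\oplus\R$. Put $\Gamma_n=SO(2n)/U(n)$. The fibrations
\begin{equation}\label{eq:fib}
\Gamma_n\longrightarrow\Gamma_{n+1}\longrightarrow S^{2n}
\end{equation}
show that $\Gamma_n\to SO/U$ is $(2n-1)$-connected. Thus stable complex structures on an oriented bundle of rank $2n$ destabilize over complexes of dimension at most $2n-1$, and homotopies between them destabilize over complexes of dimension at most $2n-2$.

Let $W^{2n}$ be compact, connected and stably complex, with a destabilization given over $\partial W$. There is a single obstruction in $H^{2n}(W,\partial W;\Z)=\Z$ to extending it. Interior connected sum with a closed stably framed manifold $X$ changes this obstruction by $(\chi(X)-2)/2$, up to a universal sign. See \cite{Ka} and \cite[Section 2]{BCS1}.

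\subsection{Three \texorpdfstring{$h$}{h}-principles}

\begin{theorem}[\cite{BEM}]\label{thm:BEM}
Every almost contact structure on a closed manifold of dimension at least three is homotopic to an overtwisted contact structure.
\end{theorem}

\begin{theorem}[\cite{EM}]\label{thm:EM}
Let $(C,J)$ be a compact connected almost complex cobordism of dimension at least four. Suppose that $\partial_\pm C$ are non-empty and connected, and that $J$ is induced along them by overtwisted contact structures $\xi_\pm$. Then $C$ has a Liouville cobordism structure with ends $\xi_\pm$ which is homotopic to $J$ relative to the boundary.
\end{theorem}

A \textbf{formal isocontact embedding} of $(K,\xi_K)$ in $(N,\xi)$ is an embedding $f$ together with a homotopy $F_s$ of monomorphisms $TK\to f^*TN$. It is required that $F_0=df$, that $F_1^{-1}(\xi)=\xi_K$, and that $F_1$ is conformally symplectic on $\xi_K$.

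\begin{theorem}[\cite{CPP}; see also \cite{HH}]\label{thm:CPP}
Let $K$ be closed and $\dim N=\dim K+2\geq5$. Every formal isocontact embedding of $K$ in $N$ is homotopic, through formal isocontact embeddings, to a genuine one.
\end{theorem}

We use Theorem \ref{thm:CPP} in the following form, which keeps track of the almost contact structure.

\begin{lemma}\label{lem:tube}
Let $(N,\xi)$ have dimension $2n-1\geq5$, let $(K,\ker\alpha)$ be a closed contact manifold of dimension $2n-3$, and let $K\times D^2\subset N$. Let $\zeta_s$ be a path of almost contact structures from $\xi$ to one that equals $\ker(\alpha+\lambda_{\st})$ near $K=K\times\{0\}$. Then there is an isotopy $\varphi_t$ of $N$ such that $\varphi_1^*\xi=\ker(\alpha+\lambda_{\st})$ near $K$. Moreover, the path $\varphi_t^*\xi$ is homotopic with fixed endpoints to $\zeta_s$ followed by a path that is constant near $K$.
\end{lemma}

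\begin{proof}
Write $\zeta_s=G_s^*\xi$ for automorphisms $G_s$ of $TN$ with $G_0=\mathrm{id}$. The inclusion $f_0$ of $K$ and the maps $G_s|_{TK}$ form a formal isocontact embedding. Theorem \ref{thm:CPP} gives a homotopy $(f_t,F^t_s)$ from it to an isocontact embedding $f_1$, with $F^1_s=df_1$. Extend $f_t$ to an ambient isotopy $\varphi_t$.

Next extend $F_s^t$ to isomorphisms $G^t_s\colon TN|_K\to f_t^*TN$ such that $G^0_s=G_s$, $G^t_0=d\varphi_t$ and $(G^t_1)^*\xi=\zeta_1$. To do so, make the extension on these three sides of the square and fill in by homotopy lifting. On the fourth side, $G^1_s$ is a path of extensions of $df_1$, that is, of normal framings.

By uniqueness of tubular neighbourhoods and the contact neighbourhood theorem, we can prolong $\varphi_t$ by an isotopy which is constant on $K$, realizes this path, and ends at a map pulling $\xi$ back to $\ker(\alpha+\lambda_{\st})$ near $K$. The family $(G^t_s)^*\xi$ is then the required homotopy of paths over $K$. It extends over $N$ by the homotopy extension property.
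\end{proof}

\section{Thin handles}

\subsection{Proof of Theorem \ref{thm:hp}}

We attach the handles one at a time. Handles of index $0$ and $1$ are Weinstein handles. Since $\Gamma_n$ is simply connected, they realize the given almost complex structure.

Suppose then that $W'\subset W$ already has a Liouville structure compatible with $J$, and that the next handle has index $k$, with $2\leq k\leq2n-3$. Put $N=\partial_+W'$.

\emph{Step 1: the handle as a product.} Write the attaching region as $S^{k-1}\times D^{2n-1-k}\times D^1$. It contains the closed connected submanifold
\[
K=S^{k-1}\times\partial\bigl(\tfrac12D^{2n-1-k}\bigr)\times\{0\}\cong S^{k-1}\times S^{2n-2-k}
\]
of codimension two. Frame its normal bundle by the radial direction and the $D^1$-direction, so that $K\times D^2\subset N$.

Let $C$ be the trace of the surgery on $S^{k-1}\times\{pt\}\subset K$ with the product framing. It is a connected cobordism from $K$ to $S^{2n-3}$. Attaching $(K\times[0,1])\times D^2$ to $W'$ only adds a collar over $K\times D^2$. The remaining part of $C\times D^2$ is a $k$-handle whose framed attaching sphere is isotopic to the given one. So it suffices to treat $W''=W'\cup(C\times D^2)$.

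\emph{Step 2: splitting $J$.} Let $e_1,e_2$ be the standard frame of $TD^2$, and assume that $J$ is orthogonal. On $C\times D^2$, the vector field $Je_1$ is a section of the unit sphere bundle of $e_1^\perp$, whose fibre is $S^{2n-2}$. Since $C$ has non-empty boundary, it has the homotopy type of a complex of dimension at most $2n-3$. Hence $Je_1$ is homotopic to $e_2$. By \eqref{eq:fib}, $J$ is homotopic over $C\times D^2$ to a product $J_C\oplus i$.

By Theorem \ref{thm:BEM} we may assume that $J_C$ is induced along $\partial_\pm C$ by overtwisted contact structures. Denote the one on $K$ by $\ker\alpha$. Extend the homotopy of $J$ over $W''$, keeping it constant near $\partial_-W$. Along $N$ it gives a path $\zeta_s$ as in Lemma \ref{lem:tube}.

\emph{Step 3: gluing.} Extend the isotopy of Lemma \ref{lem:tube} over a collar in $W'$, and pull back the Liouville form by its time-one map. The contact structure on $N$ now equals $\ker(\alpha+\lambda_{\st})$ near $K$. By the last assertion of that lemma, the new Liouville structure on $W'$ is homotopic to the deformed $J$ by a homotopy that is constant near $K$.

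Theorem \ref{thm:EM} gives a Liouville form $\lambda_C$ homotopic to $J_C$ relative to the boundary. Write $\lambda_C|_K=h\alpha$. After the fibrewise rescaling $z\mapsto\sqrt h\,z$, Lemma \ref{lem:thin} applies for all sufficiently small $\epsilon$. It gives a Liouville structure on $W'\cup(C\times D^2_\epsilon)\cong W''$. The homotopies on the two pieces agree along the gluing region, so this structure is homotopic to $J$. \qed

\section{Positive curvature over surfaces}

Throughout this section, $(F,\lambda)$ is a Liouville manifold of dimension $2m\geq2$, with Liouville field $Z$ and $\omega=d\lambda$. A function or form $\beta$ is \textbf{conical of weight $j$} if $L_Z\beta=j\beta$ outside a compact set.

Let $r\colon F\to[0,\infty)$ be the continuous function that vanishes on the skeleton, equals $1$ on the boundary of a fixed Liouville domain, and satisfies $Zr=r$. Let $\rho$ be a smooth convex function of $r$ that is a positive constant near $r=0$ and equals $r$ for large $r$. Then $\rho$ is smooth on $F$ and
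\begin{equation}\label{eq:rho}
\rho>0,\qquad 0\leq Z\rho\leq\rho .
\end{equation}

\subsection{A positive sum of Poisson brackets}

\begin{lemma}\label{lem:brackets}
There are conical functions $f_1,g_1,\dots,f_\ell,g_\ell$ of weight $1$ such that the functions $k_i$ defined by
\[
k_i\,\omega^m=m\,df_i\wedge dg_i\wedge\omega^{m-1}
\]
satisfy $\sum_ik_i\geq\rho$.
\end{lemma}

\begin{proof}
Choose finitely many conical functions $g_i$ of weight $1$ whose differentials span $T^*F$ at every point. Compactly supported functions suffice over a compact set. Over the end we use products of $r$ with functions on the ideal boundary.

The form $\rho\lambda$ is conical of weight $2$. Write it as $\sum_if_i\,dg_i$, taking at each point the solution $(f_i)$ of least Euclidean norm. This choice is smooth and respects the scaling, so the $f_i$ are conical of weight $1$. Since $m\,\lambda\wedge\omega^{m-1}=\iota_Z\omega^m$, we obtain
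\[
\sum_ik_i\,\omega^m=m\,d(\rho\lambda)\wedge\omega^{m-1}=(m\rho+Z\rho)\,\omega^m .
\]
The claim follows from \eqref{eq:rho}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surf}}\label{sec:surf}

Let $\Sigma$ have genus $g\geq\ell$. Choose an area form $\mu_1$ of total area $1$, and a small disc $D=\{u\leq u_0\}$ with polar coordinates $(u,\theta)$ in which $\mu_1=du\wedge d\theta$. Let $\mu_2\geq0$ be a $2$-form of integral $1$ supported away from $D$.

Take $\ell$ disjoint one-holed tori in $\Sigma\setminus D$. Choose closed $1$-forms $a_i,b_i$ supported in the $i$-th torus with $\int b_i\wedge a_i=1$. There are $1$-forms $c_0,c_1,\dots,c_\ell$ on $\Sigma$ with
\[
dc_0=\mu_1-\mu_2,\quad c_0|_D=u\,d\theta,\qquad dc_i=\mu_2-b_i\wedge a_i,\quad c_i|_D=0\quad(i\geq1).
\]
For $t>0$ define a $1$-form on $F\times\Sigma$ by
\[
\Lambda=\lambda+t\sum_{i=1}^{\ell}(f_ia_i+g_ib_i)+t^2\Bigl(\rho\,c_0+\sum_{i=1}^{\ell}k_ic_i\Bigr).
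\]
Decompose $d\Lambda=\omega+P+S$, where $P$ has one leg along each factor and $S$ has both legs along $\Sigma$. Then
\[
(d\Lambda)^{m+1}=(m+1)\Bigl(\omega^m\wedge S+\frac m2\,\omega^{m-1}\wedge P^2\Bigr).
\]
We have $S=t^2(\rho\,dc_0+\sum_ik_i\,dc_i)$. Since the tori are disjoint,
\[
P^2=2t^2\sum_idf_i\wedge dg_i\wedge b_i\wedge a_i+O(t^3).
\]
Therefore
\[
(d\Lambda)^{m+1}=(m+1)\,t^2\,\omega^m\wedge\Bigl(\rho\,\mu_1+\Bigl(\sum_ik_i-\rho\Bigr)\mu_2+t\,e_t\,\mu_1\Bigr).
\]
Here $e_t$ is a polynomial in $t$ whose coefficients are conical functions of weight $1$ on $F\times\Sigma$. In particular $|e_t|\leq\mathrm{const}\cdot\rho$ for $t\leq1$. By Lemma \ref{lem:brackets}, $d\Lambda$ is symplectic for small $t$.

Choose $r_0$ such that $\rho=r$ and all the $f_i,g_i$ are homogeneous on $\{r\geq r_0\}$. There $L_Z\Lambda=\Lambda$ and $\iota_Z\Lambda=0$, so $Z$ is the Liouville field of $\Lambda$. Hence $(F\times\Sigma,\Lambda)$ is a Liouville manifold whose skeleton lies in $\{r<r_0\}$. \qed

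\subsection{Substitutes for handles of index \texorpdfstring{$2n-2$}{2n-2}}

We now refine the construction so that it contains the stabilization $F\times\C$, and so that the rest of the skeleton enters $F\times\C$ through a narrow cone.

\begin{prop}\label{prop:plus}
Let $\epsilon>0$ and let $d\geq1$ be an integer. There are a closed oriented surface $\Sigma'$ with $d\mid\chi(\Sigma')$, a point $o\in\Sigma'$, a Liouville structure on $F^+=F\times\Sigma'$, and an open embedding $\iota\colon F\times\C\to F^+$ preserving the Liouville forms, such that:
\begin{enumerate}[label=(\alph*)]
\item $c_1(F^+)=c_1(F)+c_1(\Sigma')$;
\item $\iota(w,0)=(w,o)$;
\item $\iota(w,x)$ is not in the skeleton of $F^+$ if $r(w)>\epsilon|x|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Carry out the construction of Section \ref{sec:surf} with $g\equiv1\pmod d$, and fix $t$. Over $D$ we have $\Lambda=\lambda+t^2\rho\,u\,d\theta$.

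Let $q\equiv1\pmod{2d}$ be large. Send one dual pair of generators of the free group $\pi_1(\Sigma\setminus D)$ to the permutations $j\mapsto j+1$ and $j\mapsto-j$ of $\Z/q$, and send the other generators to the identity. The boundary maps to $j\mapsto j\pm2$, which is a $q$-cycle. So the associated cover has connected boundary. Cap it with a disc $D'=\{u\leq u_0\}$ with centre $o$ to obtain $\Sigma'$. Then
\[
\chi(\Sigma')=q(1-2g)+1\equiv0\pmod d .
\]
The pullback of $\Lambda$ extends over $F\times D'$ as $\lambda+qt^2\rho\,u\,d\theta$. This is a Liouville structure on $F^+$, again with skeleton in $\{r<r_0\}$. The fibres are symplectic, and their symplectic orthogonal is isomorphic to $T\Sigma'$ as an oriented bundle. This gives (a).

Put $c=2qt^2u_0$. The substitution $\frac12|x|^2=qt^2\rho(w)u$, $\arg x=\theta$ identifies $F\times D'$ with
\[
\Omega=\{|x|^2\leq c\,\rho(w)\}\subset(F\times\C,\ \lambda+\lambda_{\st}),
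\]
and preserves the Liouville forms. By \eqref{eq:rho}, $\Omega$ is invariant under the backward Liouville flow of $F\times\C$, and every backward orbit enters its interior. Both Liouville flows are complete, so they extend $\Omega\to F^+$ to an open embedding $\iota$ of all of $F\times\C$. It satisfies (b).

The inequality $|x|^2<c\,r(w)$ is preserved by the flow. A point satisfying it eventually has $r\geq r_0$. At that time it lies in $\Omega$, and hence outside the skeleton of $F^+$. So (c) holds once $q$ is large enough that $1/c\leq\epsilon$.
\end{proof}

Use coordinates $(z,x)$ on $\C^n=\C\times\C^{n-1}$. For $\eta>0$, split the unit sphere into
\[
U_\eta=S^{2n-1}\cap\{|z|^2\leq\eta|x|^2\},\qquad T_\eta=S^{2n-1}\cap\{|z|^2\geq\eta|x|^2\}.
\]
For small $\eta$, the set $U_\eta$ is a thin tube around the standard contact sphere $S^{2n-3}=\{z=0\}$. The set $T_\eta$ is diffeomorphic to $S^1\times D^{2n-2}$.

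\begin{prop}\label{prop:cap}
For every $\eta>0$ and $d\geq1$ there is a $2n$-dimensional Liouville domain $Q$ which contains the standard unit ball in its interior, with the same Liouville form, and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every flow line starting in $T_\eta$ reaches $\partial Q$. We use this to regard $T_\eta$ as a subset of $\partial Q$.
\item There is a map $\phi\colon\partial Q\to S^1$ which restricts to a homotopy equivalence on $T_\eta$.
\item The class $c_1(Q)$ is divisible by $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $F_0=\C$, with coordinate $z$. Define $F_{j+1}=F_j^+$ by Proposition \ref{prop:plus}, with parameters $\epsilon_j$ to be chosen. Then $F_j=\C\times\Sigma_1\times\dots\times\Sigma_j$ contains $\C^{j+1}$ as an open subset invariant under the Liouville flow. We arrange by induction that the cone
\[
\mathcal T_j=\{|z|^2\geq\eta(|x_1|^2+\dots+|x_j|^2)\}\setminus\{0\}
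\]
misses the skeleton of $F_j$.

This is clear for $j=0$. Suppose it holds for $j$, and let $r_j$ be the function $r$ of $F_j$. By homogeneity and compactness, $r_j\geq\kappa|z|^2$ on $\mathcal T_j$ for some $\kappa>0$. If $(w,x_{j+1})\in\mathcal T_{j+1}$, then $w\in\mathcal T_j$, so that
\[
r_j(w)>0\qquad\text{and}\qquad r_j(w)\geq\kappa\eta|x_{j+1}|^2 .
\]
By Proposition \ref{prop:plus}(c), any $\epsilon_j<\kappa\eta$ completes the induction.

Let $Q\subset F_{n-1}$ be a Liouville domain so large that its interior contains the unit ball and $\{0\}\times\Sigma_1\times\dots\times\Sigma_{n-1}$. Then (a) holds, and (c) follows from Proposition \ref{prop:plus}(a). Let $\phi$ be the argument of the first coordinate of $\C\times\Sigma_1\times\dots\times\Sigma_{n-1}$. By Proposition \ref{prop:plus}(b), the invariant plane $\{x=0\}$ is $\C\times\{pt\}$. Hence $\phi$ has degree one on the core circle of $T_\eta$.
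\end{proof}

\section{Liouville fillings}

\subsection{A bordism criterion}

Let $(M,\zeta)$ be a closed connected almost contact manifold of dimension $2n-1\geq5$. Put $\pi=\pi_1(M)$ and define $d\geq0$ by $c_1(\pi_2(M))=d\Z$. The reduction of $c_1(\zeta)$ modulo $d$ vanishes on spheres, so it is pulled back from a class $v\in H^2(B\pi;\Z/d)$. Let $B$ be the homotopy fibre of
\[
c_1-v\colon BU\times B\pi\longrightarrow K(\Z/d,2).
\]
A \textbf{$B$-structure} on a stably complex manifold $X$ is a map $f\colon X\to B\pi$ together with a homotopy between $c_1 \bmod d$ and $f^*v$. The group $H^1(X;\Z/d)$ acts transitively on the classes of such homotopies.

We have $\pi_1(B)=\pi$ and $\pi_2(B)=d\Z$. The manifold $M$ has a $B$-structure for which $M\to B$ is bijective on $\pi_1$ and surjective on $\pi_2$. We fix one, and write $\Omega^B_*$ for the bordism groups. The next statement is the Liouville counterpart of the filling theorem of \cite{BCS1}.

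\begin{prop}\label{prop:bord}
Suppose that $[M]\in\Omega^B_{2n-1}$ is represented by a Liouville fillable contact manifold $N$, with some $B$-structure on its stable complex structure. Here $N$ may be empty or disconnected. Then $\zeta$ is homotopic to a Liouville fillable and orderable contact structure.
\end{prop}

\begin{proof}
The boundary of the disc cotangent bundle $D^*S^n$ is null-bordant over $B$. We add it to $N$. Let $W$ be a $B$-bordism from $N$ to $M$.

By interior surgeries on $0$-spheres and circles, we make $W$ connected with $\pi_1(W)=\pi$. Then $\pi_2(W,M)$ is the cokernel of $\pi_2(M)\to\pi_2(W)$, and it is a finitely generated $\Z[\pi]$-module. Since $\pi_2(M)\to\pi_2(B)$ is onto, we can choose generators in the kernel of $\pi_2(W)\to\pi_2(B)$. As $2n\geq6$, they are represented by disjoint embedded spheres on which we can do $B$-surgery. Afterwards $(W,M)$ is $2$-connected.

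Next we destabilize. If $n\geq4$, connected sums with $S^3\times S^{2n-3}$ and $S^4\times S^{2n-4}$ preserve the $2$-connectivity and change the obstruction by $1$ in either direction. So we may assume that $W$ has an almost complex structure inducing the contact structure on $N$ and $\zeta$ on $M$.

If $n=3$, we destabilize relative to $N$ only, which is unobstructed. The resulting almost contact structure on $M$ is stably homotopic to $\zeta$. It is then homotopic to $\zeta$, because $\pi_5(\Gamma_3)=\pi_5(\C P^3)=0$.

By \cite{Wa}, $W$ is built on $N$ from handles of index at most $2n-3$. Theorem \ref{thm:hp} makes it a Liouville cobordism, and we glue it to the filling of $N$. The resulting filling of $M$ contains $D^*S^n$ as a Liouville subdomain. Its symplectic homology over $\Z/2$ is therefore non-zero \cite{Vi}, and its boundary is orderable \cite{CCD}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fill} (i)}

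Here $d\geq1$. We construct a manifold $N$ as in Proposition \ref{prop:bord}.

\emph{Step 1: killing the fundamental group.} Attach $2$-handles $H_1,\dots,H_k$ to $M\times[0,1]$ along circles generating $\pi$ and along one more, null-homotopic, circle. Choose the framings so that the stable complex structure extends over the handles. The possible choices for each circle are indexed by $\pi_1(U)=\Z$. For the last circle we make the choice for which $c_1$ equals $1$ on the new $2$-sphere.

The new boundary $M_1$ is simply connected, and $c_1\colon\pi_2(M_1)\to\Z$ is onto. The space $B$ associated with $M_1$ is therefore $BU$. Complex bordism vanishes in odd degrees \cite{Mil}. By Proposition \ref{prop:bord}, the stable complex structure of $M_1$ is homotopic to that of a Liouville fillable contact structure $\xi_1$.

\emph{Step 2: making the belt spheres standard.} Identify each $H_i$ with the unit ball in $\C^n$, preserving orientation, so that its belt sphere $S_i\subset M_1$ becomes $S^{2n-3}=\{z=0\}$. Since $H_i$ is contractible, we may assume that its stable complex structure is the standard one.

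The homotopy from Step 1 then restricts near $S_i$ to a stable homotopy from $\xi_1$ to $\xi_{\st}$. It destabilizes, since $\dim S_i=2n-3$. Near $S^{2n-3}$ the structure $\xi_{\st}$ has the form $\ker(\alpha+\lambda_{\st})$ in the coordinates $(x/|x|,z/|x|)$, so Lemma \ref{lem:tube} applies. After an isotopy we may thus assume that $\xi_1=\xi_{\st}$ near each $S_i$, and that the stable homotopy from Step 1 is constant there.

Choose $\eta$ so small that this holds near the copy of $U_\eta$ in each $\partial H_i$. Write $T=T_\eta$, and let $A\subset M_1$ be the complement of the interiors of the $k$ copies of $U_\eta$. We recover $M$ from $M_1$ by surgery along these tubes. As a stably complex manifold,
\[
M=A\cup\bigsqcup_{i=1}^k(-T).
\]

\emph{Step 3: attaching the substitutes.} Take $Q$ from Proposition \ref{prop:cap} for these $\eta$ and $d$, and write $\partial Q=T\cup R$. Apply Lemma \ref{lem:transplant} $k$ times, with $E$ the complement of the open unit ball in $Q$. We find that
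\[
N_0=A\cup\bigsqcup_{i=1}^kR
\]
is a Liouville fillable contact manifold.

The $B$-structure of $M$ restricts to $A$ and to each copy of $T$. We extend it from the $i$-th copy of $T$ over $\partial Q$ as follows. Let $B_0$ be the homotopy fibre of $c_1\bmod d\colon BU\to K(\Z/d,2)$. By Proposition \ref{prop:cap}(c), $Q$ has a $B_0$-structure, which we fix. A map $\gamma\colon S^1\to B\pi$, together with a null-homotopy of $\gamma^*v$, turns a $B_0$-manifold with a map to $S^1$ into a $B$-manifold. This defines a homomorphism
\[
\gamma_*\colon\Omega^{B_0}_{2n-1}(S^1)\longrightarrow\Omega^B_{2n-1}.
\]
Since $\phi|_T$ is a homotopy equivalence, we can choose $\gamma_i$ and the null-homotopy so that the resulting $B$-structure on $(\partial Q,\phi)$ restricts to the given one on the $i$-th copy of $T$.

Now $A$ and all the copies of $T$ and $R$ have $B$-structures which agree along their common boundaries. Join each $-T\subset M$ to the corresponding $T\subset\partial Q$ by a cylinder $T\times[0,1]$. This gives a bordism showing that
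\begin{equation}\label{eq:error}
[N_0]=[M]+\sum_{i=1}^k(\gamma_i)_*[\partial Q,\phi]\quad\text{in }\Omega^B_{2n-1}.
\end{equation}

\emph{Step 4: cancelling the error.} The class $[\partial Q,\phi]$ maps to zero in $\Omega^{B_0}_{2n-1}(pt)$, because $\partial Q$ bounds $Q$. So it lies in the reduced bordism of $S^1$, on which a reflection acts by $-1$. If $\bar\phi$ is the composition of $\phi$ with a reflection, then
\[
[\partial Q,\bar\phi]=-[\partial Q,\phi].
\]
Let $N$ be the disjoint union of $N_0$ and $k$ further copies of $\partial Q$, where the $i$-th copy carries the $B$-structure defined by $\bar\phi$ and $\gamma_i$. Then $N$ is Liouville fillable, and $[N]=[M]$ by \eqref{eq:error}. Proposition \ref{prop:bord} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:fill} (ii)}

By (i) we may assume that $d=0$. Then $B=BSU$. The odd-dimensional $SU$-bordism groups vanish except in degrees congruent to $1$ modulo $8$ \cite{CF}. So Proposition \ref{prop:bord} applies with $N=\emptyset$. \qed

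\subsection{Proof of Corollary \ref{cor:stable}}

The product complex structure on $S^2\times D^{2n-2}$ induces an almost contact structure on $S^2\times S^{2n-3}$ with $c_1=2$ on $S^2\times\{pt\}$. Its connected sum with any almost contact structure on $M$ satisfies Theorem \ref{thm:fill} (i). \qed

\section{Examples and applications}

\subsection{Manifolds without Weinstein fillings}\label{sec:noW}

A Weinstein filling of a connected $M^{2n-1}$, with $n\geq3$, has the same fundamental group $\pi$ as $M$ and the homotopy type of an $n$-complex. Hence $H_j(M)\to H_j(B\pi)$ vanishes for $j>n$.

If $H$ is a closed aspherical almost contact manifold of dimension $2n-1$, then $H\#(S^2\times S^{2n-3})$ violates this condition in the top degree. So none of its contact structures is Weinstein fillable, while by Corollary \ref{cor:stable} one of them is Liouville fillable. One can take $H$ to be a torus or any stably parallelizable hyperbolic manifold.

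For $k\geq2$ there are almost contact structures on $S^{8k-1}$ with no Weinstein fillable representative \cite{BCS1,BCS2}. By Theorem \ref{thm:fill} (ii), all of them have Liouville fillable, and hence tight, representatives.

\subsection{Non-orderable examples}

\begin{proof}[Proof of Corollary \ref{cor:nonord}]
If $X$ is a point, take the standard sphere \cite{EKP}. Otherwise $X\times D^4$ has dimension $2n\geq6$ and is built from handles of index at most $2n-4$. It is therefore a Liouville domain by Theorem \ref{thm:hp}. Let $W$ be its completion. The ideal boundary of $W\times\C^2$ is $X\times S^7$, and it is non-orderable by \cite{EKP,HS}.
\end{proof}

For $X=T^{2m}$ with $m\geq5$, the obstruction of Section \ref{sec:noW} in degree $2m$ shows that no contact structure on $X\times S^7$ is Weinstein fillable.

\subsection{Disconnected boundaries}

Start from $F=T^*S^1$ and apply Theorem \ref{thm:surf} repeatedly. For suitable genera this gives Liouville structures on
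\[
\R\times S^1\times\Sigma_1\times\dots\times\Sigma_{n-1}.
\]
They are Liouville manifolds with disconnected ideal boundary in every even dimension. Such manifolds were first constructed in all dimensions in \cite{MNW}, using number fields.

\end{document}
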